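\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[A nonlinear Hersch theorem]{A Hersch type theorem for Moser-Trudinger
and Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any closed surface with a continuous metric, we show that the best constants
in the Moser-Trudinger and Sobolev inequalities for the $H^1$ norm are at least
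those of the space form with the same average curvature. In particular the round
sphere has the smallest constants among all metrics of the same area. The proof
transplants radial functions to the surface by means of the Hele-Shaw flow of a
suitably chosen measure.
\end{abstract}

\maketitle

\section{Introduction\label{sec1}}

Let $(M,g)$ be a closed connected Riemannian surface with measure $\mu$ and area
$A$. For $\alpha>0$ we write
\begin{equation}
\|u\|_\alpha^2=\int_M\left(|\nabla u|^2+\alpha u^2\right)d\mu .  \label{eq1.1}
\end{equation}
The Sobolev and Moser-Trudinger inequalities say that the numbers
\begin{equation}
\sup_{\|u\|_\alpha\leq1}\int_M|u|^q\,d\mu,\qquad
\sup_{\|u\|_\alpha\leq1}\int_M\left(e^{\beta u^2}-1\right)d\mu  \label{eq1.2}
\end{equation}
are finite for $2<q<\infty$ and $0<\beta<4\pi$. The threshold $4\pi$ was found
by Moser \cite{M} for plane domains and the round sphere, and by Fontana
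\cite{F} for all smooth metrics. Hang \cite{H} showed that below this threshold
it is enough for $g$ to be continuous. These papers work with functions of mean
zero, which makes no difference to finiteness when $\beta<4\pi$. Thus the
admissible exponents do not depend on the metric. The values in (\ref{eq1.2})
do, and we ask which metric makes them smallest.

For the Poincar\'e inequality the answer is Hersch's theorem \cite{Her}: among
metrics of given area on $\mathbb{S}^2$, the round one has the largest first
eigenvalue. Yang and Yau \cite{YY} gave a bound in every genus. The round metric
is also extremal for the determinant of the Laplacian \cite{O,OPS} and for the
regularized trace of its inverse \cite{Mo}. In these three problems on the sphere
one can use the M\"obius group and explicit extremal functions. The problems
(\ref{eq1.2}) are not conformally invariant, and their nonconstant extremals are
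not explicit even on the round sphere.

We will prove the analogue of Hersch's theorem for (\ref{eq1.2}), together with
an extension to every closed surface. Let
\begin{equation}
\kappa=\frac{2\pi\chi(M)}{A},  \label{eq1.3}
\end{equation}
which is the average Gauss curvature if $g$ is smooth. Let $M_\kappa$ be the
complete simply connected surface of curvature $\kappa$. For
$\Phi:[0,\infty)\to[0,\infty)$ put
\begin{equation}
S_{\Phi,\alpha}(M,g)=\sup_{\|u\|_\alpha\leq1}\int_M\Phi(|u|)\,d\mu\in[0,\infty],
\label{eq1.4}
\end{equation}
and define $S_{\Phi,\alpha}(M_\kappa)$ in the same way.

\begin{theorem}
\label{thm1.1}Let $g$ be a continuous Riemannian metric on a closed connected
surface $M$. Assume $\Phi\in C^1([0,\infty))$, $\Phi(0)=\Phi'(0)=0$, and $\Phi'$
is nonnegative and convex. Then for every $\alpha>0$,
\begin{equation}
S_{\Phi,\alpha}(M,g)\geq S_{\Phi,\alpha}(M_\kappa).  \label{eq1.5}
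\end{equation}
\end{theorem}

There is no assumption on the curvature, the conformal class or the size of
$\alpha$. Taking $\Phi(t)=t^q$ and $\Phi(t)=e^{\beta t^2}-1$ gives

\begin{corollary}
\label{cor1.1}For all $\alpha>0$, $q>2$ and $0<\beta\leq4\pi$, the round metric
minimizes both numbers in (\ref{eq1.2}) among continuous metrics of the same area
on $\mathbb{S}^2$.
\end{corollary}

If constant functions are extremal on the round sphere, the corollary is obvious.
For $\Phi(t)=t^q$ this happens exactly when $(q-2)\alpha\leq2\kappa$ (see
\cite{BV}). In the remaining range we also settle the case of equality.

\begin{theorem}
\label{thm1.2}Let $g$ be a smooth metric on $\mathbb{S}^2$, $\alpha>0$,
$\Phi(t)=t^q$ and $(q-2)\alpha>2\kappa$. Then equality holds in (\ref{eq1.5})
only if $g$ has constant curvature.
\end{theorem}

Theorem \ref{thm1.1} comes from a transplantation principle, which goes in the
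direction opposite to symmetrization. The square of the perimeter of a geodesic
disc of area $a$ in $M_\kappa$ is
\begin{equation}
w(a)=4\pi a-\kappa a^2.  \label{eq1.6}
\end{equation}
So if a radial function on $M_\kappa$ is written as a function $\psi(a)$ of the
enclosed area, its Dirichlet energy is $\int w\psi'^2\,da$.

\begin{theorem}
\label{thm1.3}Let $g$ be a continuous Riemannian metric on a closed connected
orientable surface $M$. Let $\psi\in C^1([0,A])$, and let $\Phi,\Psi$ be
continuous on the range of $\psi$. If $\Phi\circ\psi$ is convex and
nonincreasing, then there is $u\in H^1(M)$ with values in the range of $\psi$
such that
\begin{align}
\int_M\Phi(u)\,d\mu&=\int_0^A\Phi(\psi)\,da,  \label{eq1.7}\\
\int_M\left(|\nabla u|^2+\Psi(u)\right)d\mu
&\leq\int_0^A\left(w\psi'^2+\Psi(\psi)\right)da.  \label{eq1.8}
\end{align}
\end{theorem}

Here is the idea, with $A=1$. Fix an auxiliary probability measure $\nu$ on $M$.
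Inject fluid at a point $x$, let it spread by the Hele-Shaw flow of $\nu$, and
let $h(x,z)$ be the time at which it reaches $z$. Our test functions are
$u_z(x)=\psi(h(x,z))$, regarded as functions of the \emph{source} $x$. For every
smooth positive $\nu$, (\ref{eq1.7}) and (\ref{eq1.8}) hold on average over $z$.
For the gradient term this is a limit of the Pl\"ucker formulas, and that is how
$\chi(M)$ enters. Averages are not enough, since the two conditions might hold for
different $z$. We therefore choose $\nu$ so that $\int\Phi(u_z)\,d\mu$ is almost
independent of $z$. This step replaces Hersch's center of mass normalization,
and it is where the convexity of $\Phi\circ\psi$ is used.

Several ingredients come from earlier work. Bourguignon, Li and Yau \cite{BLY}
estimated the first eigenvalue with balanced projective embeddings. Ros \cite{R}
and Karpukhin and Vinokurov \cite{KV} improved the bound of \cite{YY} by also
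using the tangent lines of a holomorphic curve. The full osculating flag is used
by Wilms \cite{W} to bound the Zhang-Kawazumi invariant. For the weak Hele-Shaw
flow on surfaces see \cite{HS,GR}. Its description by holomorphic sections
follows Berman \cite{B}, and its relation to geodesic rays of K\"ahler potentials
is due to Ross and Witt Nystr\"om \cite{RW1,RW2}. The Laplacian estimate along
geodesics that we use is that of He \cite{He} and Darvas and Lu \cite{DL}.

In Section \ref{sec2} we define $h$. In Section \ref{sec3} we bound the average
energy of $u_z$, and in Section \ref{sec4} we choose $\nu$. Theorems
\ref{thm1.3} and \ref{thm1.1} are proved in Section \ref{sec5}, and Theorem
\ref{thm1.2} in Section \ref{sec6}.

\section{Hele-Shaw domains\label{sec2}}

In Sections \ref{sec2}--\ref{sec4}, $M$ is oriented of genus $\gamma$, $g$ is
smooth and $A=1$. Thus $M$ is a Riemann surface and
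$w(a)=4\pi(a+(\gamma-1)a^2)$. Integrals are over $M$ with respect to $\mu$ unless
otherwise indicated.

Let $G_x(z)=G_z(x)$ be the Green's function, with $\Delta G_x=1-\delta_x$ and
$\int G_x=0$. Fix $C_0$ such that $G_x\geq-C_0$ for all $x$. Functions with
$1+\Delta v\geq0$ are always represented as locally the sum of a subharmonic and
a smooth function. By Green's formula they satisfy
\begin{equation}
v\leq\int v+C_0.  \label{eq2.1}
\end{equation}
We describe measures by their potentials. Let
\begin{equation*}
\cH=\left\{\varphi\in C(M): f_\varphi:=1+\Delta\varphi\in L^\infty(M),\
f_\varphi\geq0\right\},\qquad \nu_\varphi=f_\varphi\,\mu .
\end{equation*}
Put $E_b(v)=b\int v-\frac12\int|\nabla v|^2$. For $\varphi\in\cH$, $x\in M$ and
$0\leq a<1$, consider the obstacle problem
\begin{equation}
\cE_{x,a}(\varphi)=\max\left\{E_{1-a}(v):v\in H^1(M),\
v\leq\varphi+aG_x\right\}.  \label{eq2.2}
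\end{equation}
It has a unique solution $v_{x,a}$. We set
\begin{equation*}
\varphi_{x,a}=v_{x,a}-aG_x,\quad p_{x,a}=\varphi-\varphi_{x,a},\quad
\rho_{x,a}=1-a+\Delta v_{x,a},\quad\Omega_{x,a}=\{p_{x,a}>0\}.
\end{equation*}

We recall the standard facts about (\ref{eq2.2}) (see \cite{KS,GR}). The solution
is characterized by $p_{x,a}\geq0$, $\rho_{x,a}\geq0$ and
$\int p_{x,a}\rho_{x,a}=0$. The Lewy-Stampacchia inequality gives
$\rho_{x,a}\leq f_\varphi$, so $v_{x,a}\in W^{2,r}$ for all $r<\infty$. The pole
of the obstacle is harmless: by (\ref{eq2.1}), replacing $G_x$ by $\min(G_x,T)$
does not change the solution when $T$ is large. Since
$\Delta p_{x,a}=f_\varphi-\rho_{x,a}-a\delta_x$ vanishes almost everywhere on
$\{p_{x,a}=0\}$, we have
\begin{equation}
\rho_{x,a}=f_\varphi\one_{M\setminus\Omega_{x,a}},\qquad
\nu_\varphi(\Omega_{x,a})=a.  \label{eq2.3}
\end{equation}
By the $W^{2,r}$ bound and uniqueness, $v_{x,a}\in C(M)$ depends continuously on
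$(x,a)$. This gives the measurability needed below.

\begin{lemma}
\label{lem2.1}Let $\varphi,\widetilde\varphi\in\cH$.
\begin{enumerate}
\item $\varphi_{x,a}$ is the largest function $\xi\leq\varphi$ with
$1+\Delta\xi\geq a\delta_x$. In particular $p_{x,0}=0$, $p_{x,a}$ is
nondecreasing in $a$, and
$|\widetilde v_{x,a}-v_{x,a}|\leq\|\widetilde\varphi-\varphi\|_{L^\infty}$.
\item $\cE_{x,a}(\widetilde\varphi)\leq\cE_{x,a}(\varphi)
+\int(\widetilde\varphi-\varphi)\rho_{x,a}$.
\item If $\varphi^j\in\cH$, $\varphi^j\to\varphi$ uniformly and
$f_{\varphi^j}\to f_\varphi$ in $L^1$, then $\rho^j_{x,a}\to\rho_{x,a}$ in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\xi+aG_x-v_{x,a}$ is subharmonic on $\Omega_{x,a}$, and nonpositive
on its nonempty complement. The maximum principle gives (1).

By concavity, $E_{1-a}(\widetilde v_{x,a})\leq E_{1-a}(v_{x,a})
+\int(\widetilde v_{x,a}-v_{x,a})\rho_{x,a}$. Outside $\Omega_{x,a}$ we have
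$\widetilde v_{x,a}-v_{x,a}\leq\widetilde\varphi-\varphi$, so (2) follows.

By (1), each point of $\Omega_{x,a}$ lies in $\Omega^j_{x,a}$ for large $j$.
Hence $\int(\rho^j_{x,a}-\rho_{x,a})_+\to0$ by (\ref{eq2.3}). Both densities have
integral $1-a$, and (3) follows.
\end{proof}

Define the arrival time
\begin{equation}
h(x,z)=\sup\{a\in[0,1):p_{x,a}(z)=0\}.  \label{eq2.4}
\end{equation}
Then $\{h(x,\cdot)<a\}=\bigcup_{b<a}\Omega_{x,b}$. By (\ref{eq2.3}) this set has
$\nu_\varphi$ measure $a$, and it differs from $\Omega_{x,a}$ by a $\nu_\varphi$
null set. Therefore
\begin{equation}
\int\vartheta(h(x,z))\,d\nu_\varphi(z)=\int_0^1\vartheta\,da
\quad\text{for all }x\in M,\ \vartheta\in C([0,1]).  \label{eq2.5}
\end{equation}

\section{The average Dirichlet energy\label{sec3}}

\begin{proposition}
\label{prop3.1}Assume $f_\varphi$ is smooth and positive, and let
$\nu=\nu_\varphi$. For $\psi\in C^1([0,1])$ put $u_z(x)=\psi(h(x,z))$. Then
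$u_z\in H^1(M)$ for almost every $z$, and
\begin{equation}
\int\|\nabla u_z\|_{L^2}^2\,d\nu(z)\leq\int_0^1w\psi'^2\,da.  \label{eq3.1}
\end{equation}
\end{proposition}

Let $L$ be a holomorphic line bundle of degree one, with a Hermitian metric whose
first Chern form is $\nu$. For a large integer $d$, give $V=H^0(M,L^d)$ the norm
$\|s\|^2=\int|s|^2d\nu$. For $0\leq k\leq d-2\gamma$ let $F_k(x)\subset V$ be the
space of sections vanishing to order at least $k$ at $x$. By Riemann-Roch,
$\dim F_k(x)=d+1-\gamma-k$ for all $x$. So $F_k$ is a holomorphic subbundle of
$M\times V$. Let $\Pi_k(x)$ be the orthogonal projection onto $F_k(x)$. We use
the Hilbert-Schmidt inner product on operators. The next lemma is a form of the
Pl\"ucker formulas (see \cite{GH}).

\begin{lemma}
\label{lem3.1}We have $\langle\nabla\Pi_j,\nabla\Pi_k\rangle=0$ for $j\neq k$,
and
\begin{equation}
\int|\nabla\Pi_k|^2=4\pi\left(kd+k(k-1)(\gamma-1)\right).  \label{eq3.2}
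\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=x_1+ix_2$ be a local coordinate and $\partial=\partial/\partial\zeta$.
If $s$ is a local holomorphic section of $F_k$, differentiating $\Pi_ks=s$ gives
$(\bar\partial\Pi_k)s=0$ and $(\partial\Pi_k)s=(I-\Pi_k)\partial s$. The first
identity and its adjoint show $\partial\Pi_k=(\partial\Pi_k)\Pi_k$.
Differentiation in $x$ lowers the vanishing order at $x$ by at most one, so
$\partial s\in F_{k-1}$. The second identity, applied to $F_j\supset F_k$, then
gives $(\partial\Pi_j)\Pi_k=0$ for $j<k$. This proves orthogonality.

We have $|\nabla\Pi_k|^2d\mu=4|\partial\Pi_k|^2dx_1dx_2$, and the first Chern
form of $V/F_k$ is $\pi^{-1}|\partial\Pi_k|^2dx_1dx_2$. So the left side of
(\ref{eq3.2}) is $4\pi\deg(V/F_k)$. Finally $F_j/F_{j+1}$ is the tensor product
of $L^d$ and the $j$-th power of the canonical bundle. Its degree is
$d+j(2\gamma-2)$, and we sum over $0\leq j<k$.
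\end{proof}

Let $B_d=\sum|s_i|^2$, where $s_i$ is an orthonormal basis of $V$. By Tian's
theorem \cite{T,Z}, $B_d/d\to1$ uniformly. For each $z$ there is a unit vector
$e_z\in V$ with $|s(z)|^2=B_d(z)|\langle s,e_z\rangle|^2$ for all $s\in V$.
Integrating this identity gives, for every operator $T$ on $V$,
\begin{equation}
\int\|Te_z\|^2B_d(z)\,d\nu(z)=|T|^2.  \label{eq3.3}
\end{equation}
Put $b_k(x,z)=\langle\Pi_k(x)e_z,e_z\rangle\in[0,1]$.

\begin{lemma}
\label{lem3.2}Fix $x\in M$ and $0<a<1$, and let $k=\lceil ad\rceil$. Then
$b_k(x,\cdot)\to\one_{M\setminus\Omega_{x,a}}$ in $L^1(\nu)$ as $d\to\infty$.
\end{lemma}

\begin{proof}
Take $d$ so large that $d/2\leq B_d\leq2d$. For $s\in F_k(x)$ with $\|s\|=1$ let
\begin{equation*}
\xi=\varphi+\frac1{4\pi d}\log\frac{|s|^2}{2d}.
\end{equation*}
Then $\xi\leq\varphi$. By the Poincar\'e-Lelong formula, $1+\Delta\xi$ is
$d^{-1}$ times the zero divisor of $s$, so $1+\Delta\xi\geq a\delta_x$. Lemma
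\ref{lem2.1} gives $\xi\leq\varphi_{x,a}$, that is,
$|s|^2\leq2d\,e^{-4\pi dp_{x,a}}$. Taking the supremum over $s$ we get
$b_k(x,\cdot)\leq4e^{-4\pi dp_{x,a}}$, which tends to $0$ on $\Omega_{x,a}$.

By (\ref{eq3.3}), $\int b_kB_d\,d\nu=d+1-\gamma-k$. Hence
$\int b_k\,d\nu\to1-a=\nu(M\setminus\Omega_{x,a})$. Since $0\leq b_k\leq1$, the
lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Let $c_k=\psi(k/d)-\psi((k-1)/d)$ and
\begin{equation*}
T_d(x)=\psi(0)I+\sum_{k=1}^{d-2\gamma}c_k\Pi_k(x),\qquad
U_d(x,z)=\langle T_d(x)e_z,e_z\rangle .
\end{equation*}
Then
$U_d=\psi(0)+\int_0^{1-2\gamma/d}\psi'(a)\,b_{\lceil ad\rceil}\,da$.
By Lemma \ref{lem3.2} and dominated convergence, $U_d\to\psi(h)$ in
$L^2(\mu\otimes\nu)$. Applying (\ref{eq3.3}) to the derivatives of $T_d$ and
using Lemma \ref{lem3.1},
\begin{align*}
\iint|\nabla_xU_d|^2\frac{B_d(z)}d\,d\nu(z)d\mu(x)
&\leq\frac1d\int|\nabla T_d|^2\\
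&=\frac{4\pi}d\sum_{k=1}^{d-2\gamma}c_k^2\left(kd+k(k-1)(\gamma-1)\right).
\end{align*}
The last expression tends to $\int_0^1w\psi'^2da$. So $U_d$ converges weakly to
$\psi(h)$ in $L^2(\nu;H^1(M))$, and (\ref{eq3.1}) follows from lower
semicontinuity.
\end{proof}

\section{Choice of the measure\label{sec4}}

Formula (\ref{eq2.5}) holds for every $\varphi$. We now choose $\varphi$ so that,
for one given $\vartheta$, it almost holds with the two variables exchanged.

\begin{proposition}
\label{prop4.1}Let $\vartheta\in C([0,1])$ be convex and nonincreasing, and put
\begin{equation*}
m(z)=\int\vartheta(h(x,z))\,d\mu(x),\qquad c=\int_0^1\vartheta\,da.
\end{equation*}
For every $\delta>0$ there is $\varphi\in\cH$, with $f_\varphi$ smooth and
positive, such that
\begin{equation}
\int|m-c|\,d\nu_\varphi<\delta.  \label{eq4.1}
\end{equation}
\end{proposition}

The statement is unchanged by adding a constant to $\vartheta$ or multiplying it
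by a positive number, and it passes to uniform limits. So we may assume
$\vartheta$ is a finite sum
\begin{equation}
\vartheta(a)=\sum_jc_j(t_j-a)_+,\qquad c_j>0,\quad\sum_jc_j=1,\quad0<t_j<1.
\label{eq4.2}
\end{equation}
Let $\eta=-\vartheta'\geq0$. Since $\vartheta(h)=\int_0^1\eta(a)\one_{\{h<a\}}da$,
(\ref{eq2.3}) gives
\begin{equation}
(m-c)f_\varphi=\int_0^1\eta(a)\left((1-a)f_\varphi
-\int\rho_{x,a}\,d\mu(x)\right)da.  \label{eq4.3}
\end{equation}
This is the gradient of the functional
\begin{equation}
J(\varphi)=\int_0^1\eta(a)\left((1-a)E_1(\varphi)
-\int\cE_{x,a}(\varphi)\,d\mu(x)\right)da,  \label{eq4.4}
\end{equation}
which does not change when a constant is added to $\varphi$.

\begin{lemma}
\label{lem4.1}$J\geq0$ on $\cH$.
\end{lemma}

\begin{proof}
Let $v=\int v_{x,a}\,d\mu(x)$. Since $\int G_x(z)\,d\mu(x)=0$, we have
$v\leq\varphi$. Hence
$E_1(v)\leq E_1(\varphi)+\int(v-\varphi)f_\varphi\leq E_1(\varphi)$. By concavity
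of $E_{1-a}$,
\begin{equation*}
\int\cE_{x,a}(\varphi)\,d\mu(x)\leq E_{1-a}(v)\leq(1-a)E_1(v)
\leq(1-a)E_1(\varphi).\qedhere
\end{equation*}
\end{proof}

A minimizing sequence for $J$ might converge to the potential of a singular
measure, for which (\ref{eq2.3}) can fail. We need a way to decrease $J$ while
controlling the density. Let $K$ be the Gauss curvature of $g$, $B=2\max|K|$, and
\begin{equation*}
\cL(\varphi)=\esssup_M\left(\log f_\varphi-B\varphi\right).
\end{equation*}

\begin{lemma}
\label{lem4.2}For $\varphi\in\cH$, $x\in M$, $0<t<1$ and $s>0$ let
\begin{equation}
R_s=R_s^{x,t}=\sup_{0\leq a\leq t}\left(\varphi_{x,a}+as\right).  \label{eq4.5}
\end{equation}
Then $\varphi\leq R_s\leq\varphi+s$, and
$(R_s-\varphi)/s\to\min(h(x,\cdot),t)$ pointwise as $s\to0^+$. Moreover
$R_s\in\cH$ and
\begin{equation}
1+\Delta R_s\leq\exp\left(\cL(\varphi)+BR_s+4\pi s\right).  \label{eq4.6}
\end{equation}
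\end{lemma}

The proof uses two known results. Call $U_s(z)$, with $s$ in an open interval, a
\emph{subgeodesic} if $\phi_0(z)+U_{\operatorname{Re}\tau}(z)$ is
plurisubharmonic in $(z,\tau)$ for local solutions of $\Delta\phi_0=1$. A
subgeodesic is convex in $s$. Dots will denote derivatives in $s$.
\begin{itemize}
\item (Kiselman \cite{K}.) If $U$ is a subgeodesic and $a\in\mathbb{R}$, then
$\xi=\inf_s(U_s-as)$ is either identically $-\infty$ or satisfies
$1+\Delta\xi\geq0$.
\item (Chen \cite{C}, see also \cite{Bl}.) Given smooth $\sigma_0,\sigma_T$ with
$1+\Delta\sigma_0>0$, $1+\Delta\sigma_T>0$, and given $\varepsilon>0$, there is a
smooth solution on $M\times[0,T]$ of
\begin{equation}
\ddot\sigma\,(1+\Delta\sigma)-|\nabla\dot\sigma|^2=\varepsilon,\qquad
1+\Delta\sigma>0,  \label{eq4.7}
\end{equation}
with these boundary values. As $\varepsilon\to0$ it converges uniformly to the
weak geodesic. This is the largest subgeodesic whose upper limits at $s=0$ and
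$s=T$ are at most $\sigma_0$ and $\sigma_T$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem4.2}]
The first two claims follow from
$R_s-\varphi=\sup_{0\leq a\leq t}(as-p_{x,a})$ and the monotonicity of $p_{x,a}$.
For the rest we may assume $f_\varphi$ is smooth and positive. Indeed
$\varphi^j=e^{\Delta/j}\varphi$ has this property, $\varphi^j\to\varphi$
uniformly, and $\limsup\cL(\varphi^j)\leq\cL(\varphi)$. By Lemma \ref{lem2.1} the
corresponding functions (\ref{eq4.5}) converge uniformly.

\emph{Step 1. A model for $R_s$.} Let
$\theta(y)=\frac1{4\pi}\log(1+e^{4\pi y})\geq y_+$ and
$\Theta_s=t\,\theta(s-G_x)$. In a holomorphic coordinate $\zeta$ centered at $x$,
$e^{-4\pi G_x}$ is $|\zeta|^2$ times a smooth positive function. So $\Theta$ is
smooth. It is a subgeodesic, because $\phi_0-G_x$ is subharmonic and
\begin{equation*}
\phi_0+\Theta_s=(1-t)\phi_0
+\frac t{4\pi}\log\left(e^{4\pi\phi_0}+e^{4\pi(s+\phi_0-G_x)}\right).
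\end{equation*}
We have $1+\Delta\Theta_s=1-t\theta'+t\theta''|\nabla G_x|^2>0$. Since
$\theta''(y)\leq4\pi e^{4\pi y}$ and $e^{-4\pi G_x}|\nabla G_x|^2$ is bounded,
\begin{equation}
\cL(\Theta_T)\leq4\pi T+C_1\quad\text{for }T>0,  \label{eq4.8}
\end{equation}
with $C_1$ independent of $T$. Let $\sigma^T$ be the weak geodesic on $[0,T]$
from $\varphi$ to $\Theta_T$.

\emph{Step 2. For fixed $s$, $\sigma_s^T\to R_s$ uniformly as $T\to\infty$.} By
(\ref{eq2.1}) we can fix $C>0$ with $\Theta_0-C\leq\varphi$ and
$\varphi_{x,a}\leq C-aG_x$ for $0\leq a\leq t$. The subgeodesic
$\varphi_{x,a}+as-Cs/T$ is at most $\varphi$ at $s=0$, and at most
$a(T-G_x)\leq\Theta_T$ at $s=T$. Hence $\sigma^T_s\geq R_s-Cs/T$.

For the opposite bound define
\begin{equation*}
U_s=\begin{cases}
\max\left(\sigma_s^T-(C+1)s/T,\ \Theta_s-C\right),&0\leq s\leq T,\\
\Theta_s-C,&s\geq T.
\end{cases}
\end{equation*}
The maximum equals $\Theta_s-C$ near $s=T$. So $U$ is a subgeodesic on
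$(0,\infty)$, with $U_0=\varphi$ and $U-\Theta$ bounded. Put
$\xi_a=\inf_{s>0}(U_s-as)\leq\varphi$. If $a>t$, then $\xi_a\equiv-\infty$. If
$0\leq a\leq t$, the choice $s=G_x$ shows that $\xi_a+aG_x$ is bounded above near
$x$. By Kiselman's principle, $\xi_a\equiv-\infty$ or
$1+\Delta\xi_a\geq a\delta_x$, so $\xi_a\leq\varphi_{x,a}$. It follows that
$\xi_a+as\leq R_s$ for all real $a$. By convexity in $s$,
$U_s=\sup_a(\xi_a+as)\leq R_s$. Hence $\sigma^T_s\leq R_s+(C+1)s/T$.

\emph{Step 3. The Laplacian estimate.} This is the one dimensional case of the
estimate in \cite{He,DL}, and we include the computation. Let $\sigma$ solve
(\ref{eq4.7}) with boundary values $\varphi$ and $\Theta_T$. Put
\begin{equation*}
f=1+\Delta\sigma,\quad l=\log f,\quad X=\frac{\nabla\dot\sigma}f,\quad
H=\frac{\nabla^2\dot\sigma}f,\quad
r=\frac{\ddot\sigma}f=|X|^2+\frac\varepsilon{f^2}.
\end{equation*}
The operator $\cD v=\ddot v-2X\cdot\nabla\dot v+r\Delta v$ is elliptic. Apply
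$f^{-1}\Delta$ to $\ddot\sigma=(|\nabla\dot\sigma|^2+\varepsilon)/f$. By
Bochner's formula,
\begin{equation*}
\ddot l+\dot l^2=2|H|^2+2X\cdot\nabla\dot l+2\dot l\,X\cdot\nabla l+2K|X|^2
-4H(X,\nabla l)+r\left(|\nabla l|^2-\Delta l\right).
\end{equation*}
Let $H_0$ be the trace free part of $H$. Since $\operatorname{tr}H=\dot l$ and
$\sqrt2\,|H_0(X,\nabla l)|\leq|H_0||X||\nabla l|$,
\begin{equation*}
\cD l=2|H_0|^2-4H_0(X,\nabla l)+r|\nabla l|^2+2K|X|^2\geq-B|X|^2.
\end{equation*}
Also $\cD\sigma=2\varepsilon/f-r$. Hence
$\cD(l-B\sigma)\geq B\varepsilon(f^{-2}-2f^{-1})\geq-B\varepsilon$. The maximum
principle gives
\begin{equation*}
l-B\sigma\leq\left(1-\frac sT\right)\cL(\varphi)+\frac sT\cL(\Theta_T)
+\frac{B\varepsilon}2s(T-s).
\end{equation*}
Let $\varepsilon\to0$ and then $T\to\infty$. By (\ref{eq4.8}) and Step 2, we get
$R_s\in\cH$ and (\ref{eq4.6}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4.1}]
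Let $\Lambda(\varphi)=\cL(\varphi)+B\int\varphi$. It does not change when a
constant is added to $\varphi$, and by (\ref{eq2.1}),
\begin{equation*}
\Lambda(\varphi)\geq\log\|f_\varphi\|_{L^\infty}-BC_0\geq-BC_0.
\end{equation*}
Fix $\varepsilon>0$. By Lemma \ref{lem4.1}, a minimizing sequence for
$J+\varepsilon\Lambda$ on $\cH$ has uniformly bounded densities. After
normalizing $\int\varphi=0$, a subsequence converges in $C^1$. Along it $J$ is
continuous, by Lemma \ref{lem2.1}(2), and $\Lambda$ is lower semicontinuous. So
there is a minimizer $\varphi\in\cH$.

With the coefficients of (\ref{eq4.2}), define
\begin{equation*}
\varphi^s=\sum_jc_j\int R_s^{x,t_j}\,d\mu(x).
\end{equation*}
This is a convex combination, precisely because $\vartheta$ is convex. By Lemma
\ref{lem4.2}, $\varphi^s\in\cH$, $\varphi\leq\varphi^s\leq\varphi+s$ and
$f_{\varphi^s}\leq\exp(\cL(\varphi)+B\varphi+(4\pi+B)s)$. Hence
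\begin{equation}
\Lambda(\varphi^s)\leq\Lambda(\varphi)+(4\pi+2B)s.  \label{eq4.9}
\end{equation}
Since $\min(h,t)=t-(t-h)_+$, we also have
\begin{equation}
\frac{\varphi^s-\varphi}s\to\sum_jc_jt_j-m\quad\text{in }L^1(\mu)
\text{ as }s\to0^+.  \label{eq4.10}
\end{equation}

Let $\rho^s_{x,a}$ be the density (\ref{eq2.3}) for $\varphi^s$. By the concavity
of $E_1$, and Lemma \ref{lem2.1}(2) applied at $\varphi^s$,
\begin{equation*}
J(\varphi^s)-J(\varphi)\leq\int(\varphi^s-\varphi)\,W_s,
\end{equation*}
where
\begin{equation*}
W_s=\int_0^1\eta(a)\left((1-a)f_\varphi-\int\rho^s_{x,a}\,d\mu(x)\right)da.
\end{equation*}
For $s\leq1$ the functions $\rho^s_{x,a}$ are uniformly bounded. By Lemma
\ref{lem2.1}(1) they converge to $\rho_{x,a}$ as distributions. So by
(\ref{eq4.3}), $W_s\to(m-c)f_\varphi$ in the weak$^*$ topology of $L^\infty$.
Using (\ref{eq4.10}) and $\int(m-c)\,d\nu_\varphi=0$, we obtain
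\begin{equation*}
\limsup_{s\to0^+}\frac{J(\varphi^s)-J(\varphi)}s\leq-\int(m-c)^2d\nu_\varphi .
\end{equation*}
Together with (\ref{eq4.9}) and the minimality of $\varphi$, this gives
\begin{equation*}
\int(m-c)^2d\nu_\varphi\leq(4\pi+2B)\varepsilon .
\end{equation*}
So (\ref{eq4.1}) holds if $\varepsilon$ is small. By (\ref{eq4.3}) and Lemma
\ref{lem2.1}(3), it still holds for $e^{\Delta/j}\varphi$ when $j$ is large. This
potential has a smooth positive density.
\end{proof}

\section{Comparison with space forms\label{sec5}}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
By scaling and adding a constant to $\Psi$, we can assume $A=1$ and $\Psi\geq0$.
First let $g$ be smooth. Given $0<\delta<1$, apply Proposition \ref{prop4.1} to
$\vartheta=\Phi\circ\psi$, with $\delta^2$ in place of $\delta$. Let
$u_z=\psi(h(\cdot,z))$. Then
\begin{equation*}
\left|\int\Phi(u_z)-\int_0^1\Phi(\psi)\,da\right|\leq\delta
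\end{equation*}
for $z$ in a set of $\nu_\varphi$ measure at least $1-\delta$. By (\ref{eq2.5})
and Proposition \ref{prop3.1}, this set contains a point $z$ with
\begin{equation*}
\int\left(|\nabla u_z|^2+\Psi(u_z)\right)
\leq\frac1{1-\delta}\int_0^1\left(w\psi'^2+\Psi(\psi)\right)da.
\end{equation*}
These functions take values in the range of $\psi$. As $\delta\to0$, a
subsequence converges weakly in $H^1$ and almost everywhere. The limit satisfies
(\ref{eq1.7}) and (\ref{eq1.8}). If $g$ is only continuous, approximate it
uniformly by smooth metrics of area one and pass to the limit in the same way.
\end{proof}

To apply Theorem \ref{thm1.3} we need to know that extremal functions on
$M_\kappa$ are convex in the area variable. Suppose a radial $C^2$ function
solves $-\Delta u=F(u)$ on a closed geodesic disc of area $R$, or on the whole
sphere of area $R=4\pi/\kappa$. Then its profile satisfies
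$w\psi'=-\int_0^aF(\psi)$, so $\psi\in C^1([0,R])$ and
\begin{equation}
(w\psi')'=-F(\psi).  \label{eq5.1}
\end{equation}

\begin{lemma}
\label{lem5.1}Let $\psi\in C^1([0,R])$ be a nonincreasing solution of
(\ref{eq5.1}), where $F$ is $C^1$ and convex on the range of $\psi$. Assume
either $\kappa>0$ and $R=4\pi/\kappa$, or $\kappa\leq0$ and $F(\psi(R))=0$. Then
$\psi$ is convex.
\end{lemma}

\begin{proof}
Let $Y=w^2\psi''=-w(F(\psi)+w'\psi')$. In both cases $Y(0)=0$ and $Y(R)\geq0$.
Differentiating (\ref{eq5.1}) gives
\begin{equation}
Y'=w|\psi'|\left(F'(\psi)-2\kappa\right).  \label{eq5.2}
\end{equation}
The last factor is nonincreasing in $a$. So $Y'$ can change sign only from
positive to negative, and $Y\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Write $\Phi'(t)=\int_0^t\phi$ with $\phi$ nondecreasing, and set $\phi=0$ on
$(-\infty,0)$. Replacing $\phi(t)$ by $j\int_{t-1/j}^t\min(\phi,j)$ gives
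functions $\Phi_j\leq\Phi$ which satisfy the same hypotheses and converge
pointwise to $\Phi$. By Fatou's lemma it is enough to treat each $\Phi_j$. So we
assume $\Phi\in C^2$, $\Phi''$ is bounded and $\Phi\not\equiv0$. The hypotheses
imply
\begin{equation}
y\mapsto\Phi(\sqrt y)\text{ is convex},\qquad2\Phi(t)\leq t\Phi'(t).
\label{eq5.3}
\end{equation}

First let $M$ be orientable. If $\kappa>0$, let $N=M_\kappa$ and $R=A$. If
$\kappa\leq0$, let $N$ be a geodesic disc in $M_\kappa$ of area $R>A$. Let $S$ be
the supremum of $\int_N\Phi(|u|)$ over $u\in H_0^1(N)$ with $\|u\|_\alpha\leq1$.
Since $R$ is arbitrary in the second case, it is enough to show
$S_{\Phi,\alpha}(M,g)\geq S$.

By Rellich's theorem and symmetrization, $S$ is attained by a nonnegative radial
nonincreasing function of norm one. Its profile $\psi$ solves (\ref{eq5.1}) with
$F(t)=\lambda\Phi'(t)-\alpha t$, for some $\lambda>0$. By Lemma \ref{lem5.1},
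$\psi$ is convex. Hence $\Phi(b\psi)$ is convex and nonincreasing for every
$b>0$. If $\kappa>0$, Theorem \ref{thm1.3} with $\Psi(t)=\alpha t^2$ gives
$u\geq0$ on $M$ with $\|u\|_\alpha\leq1$ and $\int\Phi(u)=S$, as required.

If $\kappa\leq0$, we must first restrict $\psi$ to $[0,A]$. Put
\begin{equation*}
I_1=\int_0^A\psi\Phi'(\psi)\,da>0,\qquad I_2=\int_A^R\psi\Phi'(\psi)\,da,\qquad
b^2=1+\frac{I_2}{I_1}.
\end{equation*}
Multiply (\ref{eq5.1}) by $\psi$. Integration over $[0,R]$ gives
$\lambda(I_1+I_2)=1$. Integration over $[0,A]$ gives
\begin{equation*}
b^2\int_0^A\left(w\psi'^2+\alpha\psi^2\right)da
=b^2\left(\lambda I_1+(w\psi\psi')(A)\right)\leq1.
\end{equation*}
By (\ref{eq5.3}),
\begin{equation*}
\int_0^A\Phi(b\psi)\,da\geq\int_0^A\Phi(\psi)\,da+\frac{b^2-1}2I_1
=\int_0^A\Phi(\psi)\,da+\frac{I_2}2\geq S.
\end{equation*}
Now apply Theorem \ref{thm1.3} to $b\psi$ on $[0,A]$.

If $M$ is not orientable, its orientable double cover $\widetilde M$ has the same
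$\kappa$. For $\widetilde u\in H^1(\widetilde M)$ put
$u(x)=(\widetilde u(x_1)^2+\widetilde u(x_2)^2)^{1/2}$, where $x_1,x_2$ are the
points over $x$. Then $\|u\|_\alpha\leq\|\widetilde u\|_\alpha$. By
(\ref{eq5.3}), $\Phi(\sqrt y)$ is superadditive, so
$\int_M\Phi(u)\geq\int_{\widetilde M}\Phi(|\widetilde u|)$. Hence (\ref{eq1.5})
for $\widetilde M$ implies (\ref{eq1.5}) for $M$.
\end{proof}

Theorem \ref{thm1.3} also covers other problems with one constraint.

\begin{example}
\label{ex5.1}For $\tau>0$, the round metric maximizes the logarithmic Sobolev
constant
\begin{equation*}
\inf\left\{\int\left(\tau|\nabla u|^2-u^2\log u^2\right)d\mu:
\int u^2d\mu=1\right\}
\end{equation*}
among continuous metrics of the same area on $\mathbb{S}^2$.
\end{example}

\begin{proof}
On the round sphere there is a smooth positive minimizer \cite{Ro}, which we can
take radial and nonincreasing. It solves (\ref{eq5.1}) with the convex function
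$F(t)=\tau^{-1}(t\log t^2+\lambda t)$. By Lemma \ref{lem5.1}, $\psi^2$ is convex.
Apply Theorem \ref{thm1.3} with $\Phi(t)=t^2$ and
$\Psi(t)=-\tau^{-1}t^2\log t^2$.
\end{proof}

\begin{remark}
\label{rmk5.1}On $\mathbb{S}^2$ with $A=1$, the choice $\psi(a)=1-2a$,
$\Phi(t)=t$ and $\Psi(t)=-\lambda t^2$ with $\lambda>8\pi$ recovers Hersch's
inequality. On the other hand, Moser's normalization $\|\nabla u\|_{L^2}\leq1$,
$\int u\,d\mu=0$ involves a second constraint. Our argument does not compare the
suprema under that normalization.
\end{remark}

\section{The case of equality\label{sec6}}

We now prove Theorem \ref{thm1.2}. Normalize $A=1$, and let $S$ be the common
value of the two sides of (\ref{eq1.5}). Let $\psi$ be the profile of a
nonnegative radial nonincreasing maximizer on the round sphere. It is positive
and smooth on $[0,1]$, and solves (\ref{eq5.1}) with
\begin{equation*}
F(t)=S^{-1}t^{q-1}-\alpha t.
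\end{equation*}
Since $(q-2)\alpha$ exceeds the first eigenvalue $2\kappa$, the second variation
shows that $\psi$ is not constant. By the strong maximum principle,
$4\pi\psi'(1)=F(\psi(1))\neq0$. As $\psi$ is convex, $\psi'<0$ on $[0,1]$. So we
can define smooth functions $b,k\geq0$ on $I=\psi([0,1])$ by
\begin{equation}
b(\psi)=w\psi'^2,\qquad k(\psi)=\frac{\psi''}{\psi'^2}.  \label{eq6.1}
\end{equation}

\begin{lemma}
\label{lem6.1}$k'\leq0$ on $I$.
\end{lemma}

\begin{proof}
We show that $n=k\circ\psi$ is nondecreasing. Let $Q=w|\psi'|$, so that
$Q'=F(\psi)$ and $n=w^2\psi''/Q^2$. By (\ref{eq5.2}), $Qn'=F'-2\kappa-2nF$, where
$F$ and its derivatives are evaluated at $\psi$. Differentiating again,
\begin{equation}
(Q^3n')'=Q^2|\psi'|\left(2nF'-F''\right).  \label{eq6.2}
\end{equation}
On $(0,1)$ the right side has the sign of $2n(F'/F'')_+-1$. The function
$(F'/F'')_+$ is nondecreasing in $t$. Indeed, where $F'>0$ we have
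$y:=\alpha St^{2-q}/(q-1)<1$, and
\begin{equation*}
\left(\frac{F'}{F''}\right)'=\frac{1-(3-q)y}{q-2}>0.
\end{equation*}
Suppose $n'<0$ on a maximal open interval. Then $Q^3n'$ vanishes at both ends.
On this interval $2n(F'/F'')_+-1$ is nonincreasing in $a$, so the right side of
(\ref{eq6.2}) can change sign only from positive to negative. Hence
$Q^3n'\geq0$ there, a contradiction.
\end{proof}

\begin{lemma}
\label{lem6.2}There is a probability measure on the set of smooth solutions
$u:M\to I$ of $-\Delta u=F(u)$, with expectation $\EE$, such that for all
$x\in M$ and $j\in C^\infty(I)$,
\begin{equation}
\EE\,j(u(x))=\int_0^1j(\psi)\,da,\qquad
\EE\left[j(u(x))|\nabla u(x)|^2\right]=\int_0^1j(\psi)b(\psi)\,da.
\label{eq6.3}
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop4.1} to $\vartheta=\psi^q$, and push $\nu_\varphi$
forward to $L^2(M)$ by $z\mapsto u_z$. By (\ref{eq2.5}) and (\ref{eq3.1}), the
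mean of $\|u_z\|_\alpha^2$ is at most one. So these measures are tight, and we
take a weak limit as $\delta\to0$. For the limit, $\EE\|u\|_\alpha^2\leq1$.
Almost surely $u$ has values in $I$ and $\int u^q=S$, which forces
$\|u\|_\alpha\geq1$. Hence almost every $u$ is a maximizer of norm one, and solves
$-\Delta u=F(u)$. Solutions with values in $I$ are bounded in every $C^r(M)$.

By (\ref{eq2.5}), the first identity in (\ref{eq6.3}) holds after integration
against any continuous function of $x$. By continuity it holds for all $x$. Apply
it to a function $\widetilde\jmath$ with $\widetilde\jmath\,''=j$, and take the
Laplacian in $x$. This gives
\begin{equation*}
\EE\left[j(u)|\nabla u|^2\right]=\EE\left[\widetilde\jmath\,'(u)F(u)\right]
=\int_0^1\widetilde\jmath\,'(\psi)F(\psi)\,da.
\end{equation*}
The second identity follows from (\ref{eq5.1}) by integration by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
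We average an integral identity of the kind used in \cite{BV}. Choose $f>0$ on
$I$ with $f'=-kf$. For a solution $u:M\to I$ put $P=|\nabla u|^2$, and let $T$ be
the trace free part of $\nabla^2u-k(u)\,du\otimes du$. By Bochner's formula,
\begin{equation*}
|T|^2=\tfrac12\Delta P+(F'-K)P-\tfrac12F^2-k\,\nabla u\cdot\nabla P-kFP
+\tfrac12k^2P^2.
\end{equation*}
Here and below, functions on $I$ are evaluated at $u$. Multiply by $f$ and
integrate by parts. The coefficient of $P^2$ is
$\frac12f''+(fk)'+\frac12fk^2=\frac12fk'$, and we get
\begin{equation}
\int f|T|^2=\int f\left(\tfrac12k'P^2+\left(F'-\tfrac32kF-K\right)P
-\tfrac12F^2\right).  \label{eq6.4}
\end{equation}

The same identity holds for $\psi$ on the round sphere. There $P=b$, and $T=0$
because $a$ is an affine function of the height. Take the expectation of
(\ref{eq6.4}) and subtract the identity on the round sphere. The expectations in
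(\ref{eq6.3}) do not depend on $x$, and $\int K=\kappa$. So all terms cancel
except the one with $P^2$. Using (\ref{eq6.3}) again, and then Lemma
\ref{lem6.1},
\begin{equation*}
\EE\int f|T|^2=\tfrac12\,\EE\int fk'\left(P^2-b^2\right)
=\tfrac12\,\EE\int fk'\left(P-b\right)^2\leq0.
\end{equation*}
Hence $T=0$ almost surely. By (\ref{eq6.1}), the Hessian of $\psi^{-1}(u)$ is then
a multiple of $g$. So rotating its gradient by a right angle gives a Killing
field.

Suppose $K$ is not constant. Then the space of Killing fields has dimension at
most one, and since $M=\mathbb{S}^2$ they have a common zero $x_0$. Thus
$\nabla u(x_0)=0$ almost surely. This contradicts the second identity in
(\ref{eq6.3}) with $j=1$.
\end{proof}

\end{document}
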